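\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{exa}{Example}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BD}{\mathbb D}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\FM}{\mathfrak m}
\newcommand{\FN}{\mathfrak n}
\newcommand{\FP}{\mathfrak p}
\newcommand{\FQ}{\mathfrak q}
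\newcommand{\FW}{\mathfrak w}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\PMap}{PMap}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Thu}{Thu}
\DeclareMathOperator{\rot}{rot}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{On the number of reducible mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of reducible mapping classes which move a point of Teichm\"uller space by at most $R$ is asymptotic to a constant times $e^{(h-1)R}$, where $h\ge 4$ is the dimension of that space. We also determine how these mapping classes are distributed.
\end{abstract}

\maketitle

\section{Introduction}
In what follows $\Sigma$ is a connected, oriented surface of genus $g$ with $r$ punctures, whose Teichm\"uller space $\CT(\Sigma)$ has dimension $h=6g-6+2r\ge 4$. Curves are simple, essential and non-peripheral, and are taken up to isotopy. A {\em length function} is a continuous function on the space $\ML(\Sigma)$ of measured laminations which is homogeneous of degree one and positive away from $0$. We write $\delta_p$ for the unit mass at $p$.

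\subsection*{Counting by Nielsen--Thurston type}
Two length functions $F$ and $G$ assign to each element $\phi$ of the mapping class group $\Map(\Sigma)$ the size
\begin{equation}\label{eq size}
\Vert\phi\Vert_{F,G}=\max_{\lambda\in\ML(\Sigma)\setminus\{0\}}\frac{F(\phi\lambda)}{G(\lambda)}.
\end{equation}
If $F$ and $G$ are the square roots of the extremal length functions of $X,X'\in\CT(\Sigma)$, then $\log\Vert\phi\Vert_{F,G}$ is the Teichm\"uller distance $d_\CT(X,\phi X')$, by Kerckhoff's formula \cite{Kerckhoff}. Hyperbolic length functions give Thurston's Lipschitz distance. Let $\CN\subset\Map(\Sigma)$ be the set of elements which are not pseudo-Anosov. Our aim is to find the asymptotic cardinality of
$${\bf N}_{F,G}(L)=\{\phi\in\CN\text{ with }\Vert\phi\Vert_{F,G}\le L\}.$$

For closed surfaces, Athreya, Bufetov, Eskin and Mirzakhani \cite{ABEM} proved that the number of all mapping classes with $d_\CT(X,\phi X')\le R$ is asymptotic to a constant times $e^{hR}$. Maher \cite{Maher} showed that the proportion of those lying in $\CN$ tends to $0$, and Erlandsson, Souto and Tao \cite{EST} obtained this for other sizes by means of currents. Yang \cite{Yang} proved that the decay is exponential. The best estimates we know of are due to Dowdall and Masur \cite{DM}, who studied the lattice point problem for each Nielsen--Thurston type. Up to multiplicative constants, they bound the number of reducible elements from below by $e^{(h-1)R}$ and from above by $e^{(h-1+\epsilon)R}$ for every $\epsilon>0$. For elements of finite order they prove such bounds with $h/2$ in place of $h-1$.

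This leaves open the order of growth of the reducible elements, and with it the existence of an asymptotic formula. The $\epsilon$ cannot always be dropped: for the once-punctured torus, where $h=2$, an additional factor $R$ appears (Example \ref{ex torus}). We settle the question for all $h\ge 4$:

\begin{thm}\label{main counting}
For any two length functions $F$ and $G$, the limit
$$\lim_{L\to\infty}\frac{\vert{\bf N}_{F,G}(L)\vert}{L^{h-1}}$$
exists and is positive and finite. It does not change if one only counts reducible elements of infinite order.
\end{thm}

For the Teichm\"uller metric this reads as follows:

\begin{cor}\label{cor teich}
For all $X,X'\in\CT(\Sigma)$ there is $C(X,X')>0$ with
$$\vert\{\phi\in\Map(\Sigma)\text{ reducible with }d_\CT(X,\phi X')\le R\}\vert\sim C(X,X')\cdot e^{(6g-7+2r)R}$$
as $R\to\infty$.\qed
\end{cor}

The constant is the sum of a convergent series with one term for each curve, and these terms describe a typical element of $\CN$. Call a curve {\em periodic} for $\phi$ if some positive power of $\phi$ fixes it.

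\begin{thm}\label{main typical}
For any two length functions $F,G$ and any curve $\alpha$, the limit
$$p_\alpha=\lim_{L\to\infty}\frac{\vert\{\phi\in{\bf N}_{F,G}(L)\text{ whose only periodic curve is }\alpha\}\vert}{\vert{\bf N}_{F,G}(L)\vert}$$
exists and is positive. Moreover $\sum_\alpha p_\alpha=1$, and $\sum_{F(\alpha)\ge D}p_\alpha=O(1/D)$ as $D\to\infty$.
\end{thm}

Thus a random reducible mapping class has a single reducing curve, and the length of this curve remains bounded in probability as $L$ grows.

\subsection*{Distribution of rescaled mapping classes}
Dowdall and Masur work with the hierarchical structure of Teichm\"uller space. We do not use their results. We start instead from the method by which Erlandsson and Souto \cite{ES} study the orbit of a tuple of curves. They rescale the orbit inside a product of spaces of currents and argue in three steps. Unique ergodicity forces the entries of a limiting tuple to be multiples of one lamination. Ergodicity of the Thurston measure then splits every limit measure as a product. Finally, the unknown factor is found by moving the mapping class to the other side of the intersection form $\iota$. We apply this method to the tuple consisting of all curves, that is, to the mapping class itself. For lattices in Lie groups, rescaled group elements were considered by Maucourant \cite{Maucourant}.

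Let $\CE$ be the closure of $\{t\phi\text{ with }t>0,\ \phi\in\Map(\Sigma)\}$ in the space of continuous self-maps of $\ML(\Sigma)$, endowed with the compact-open topology. Formula \eqref{eq size} defines a continuous function on the metrizable space $\CE$. A subset of $\CE$ is {\em bounded} if this function is bounded on it, a property which does not depend on $F$ and $G$. Convergence of measures on $\CE$ will mean convergence of the integrals of all bounded continuous functions with bounded support. We are interested in the measures
$$m(L)=\frac 1{L^{h-1}}\sum_{\phi\in\CN}\delta_{\frac 1L\phi}.$$
Given a curve $\alpha$, let $Y_1,\dots,Y_k$ be those components of $\Sigma\setminus\alpha$ which are not pairs of pants, set $d_j=\dim\ML(Y_j)$, and consider the maps
\begin{equation}\label{eq model}
\nu\mapsto\vert s\vert\,\iota(\alpha,\nu)\cdot\alpha+\sum_{j=1}^k t_j\,\iota(\mu_j,\nu)\cdot\lambda_j
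\end{equation}
where $s\in\BR$, $t_j\ge 0$, and $\lambda_j,\mu_j\in\ML(Y_j)$ have unit length. Distribute these parameters independently: $s$ by Lebesgue measure, $t_j$ by $t^{d_j-1}dt$, and $\lambda_j,\mu_j$ by the projectivized Thurston measure. Up to a constant factor and finitely many symmetries, this defines a measure $\FM_\alpha$ on $\CE$. The precise definition is \eqref{eq malpha}. Our main result is the following:

\begin{thm}\label{main}
The measure $\FM=\sum_\alpha\FM_\alpha$, where $\alpha$ ranges over all curves in $\Sigma$, is finite on bounded subsets of $\CE$, and $\lim_{L\to\infty}m(L)=\FM$.
\end{thm}

The method of \cite{ES} shows that the stabilizer of $\alpha$ contributes $\FM_\alpha$. These contributions cannot simply be added up, because a mapping class can fix infinitely many curves, or only very long ones, or can permute its reducing curves. We must prove that finitely many stabilizers account for almost all of $\CN$. To do so we use a version of Dirichlet's approximation theorem to replace a periodic curve of $\phi$ by a curve $\beta$ which is only almost invariant, but whose length is not much more than $\sqrt L$. We then write $\phi=ab^{-1}$, with $a$ and $b$ each making half of the displacement. The curve $\beta$ can be read from $a$, and it confines $b$ to a coset of a curve stabilizer. If $\beta$ is long, then this coset contains few elements of the right size.
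\medskip

Section \ref{sec background} collects the facts we need. In Section \ref{sec independence} we prove that a random mapping class and its inverse are asymptotically independent, and in Section \ref{sec stabilizer} we deduce the analogue of Theorem \ref{main} for one stabilizer. Almost invariant curves are counted in Section \ref{sec almost} and constructed in Section \ref{sec short}. The three theorems above are proved in Section \ref{sec main}, and Section \ref{sec examples} contains examples.

\section{Background}\label{sec background}
We write $A\lesssim B$ if $A\le CB$ for a constant $C$ which depends only on $\Sigma$ and on the auxiliary choices made in this section, and $A\asymp B$ if $A\lesssim B\lesssim A$. General references are \cite{FM,FLP,ES book}.

\subsection{Laminations}\label{subsec laminations}
A {\em system} is a formal sum of finitely many distinct curves with positive weights. The curves may cross each other, and we extend $\iota$ bilinearly. An {\em integral multicurve} is a possibly empty system of disjoint curves with integer weights. A finite family of measured laminations {\em fills} if every non-zero measured lamination has positive intersection number with one of its members. This is an open condition. A measured lamination $\lambda$ is {\em generic} if it is uniquely ergodic and meets every curve. In that case $\iota(\lambda,\mu)=0$ implies that $\mu$ is a multiple of $\lambda$.

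Fix a filling system $\sigma$ with all weights equal to $1$, and set
$$\ell(\lambda)=\iota(\sigma,\lambda),\qquad\Vert\phi\Vert=\iota(\sigma,\phi\sigma)=\Vert\phi^{-1}\Vert.$$
By compactness of the space of projective measured laminations, any two length functions are comparable and $\iota(\lambda,\mu)\lesssim\ell(\lambda)\ell(\mu)$. In particular
\begin{equation}\label{eq stretch}
\ell(\phi\lambda)=\iota(\phi^{-1}\sigma,\lambda)\lesssim\Vert\phi\Vert\,\ell(\lambda).
\end{equation}
For $A\in\CE$ we let $A\sigma$ be the formal sum of the images of the components of $\sigma$, and we set $\Vert A\Vert=\iota(\sigma,A\sigma)$. By \eqref{eq stretch}, the functions $\Vert\cdot\Vert$ and $\Vert\cdot\Vert_{F,G}$ are comparable on $\Map(\Sigma)$, and hence on $\CE$.

The Dehn twist $T_\alpha$ satisfies
\begin{equation}\label{eq twist}
\big\vert\,\iota(T_\alpha^k\beta,\gamma)-\vert k\vert\,\iota(\alpha,\beta)\,\iota(\alpha,\gamma)\,\big\vert\le\iota(\beta,\gamma)
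\end{equation}
for all curves $\beta,\gamma$ and all $k\in\BZ$ \cite[Proposition 3.4]{FM}.

We will twice use the following standard surgery. Let $Y$ be a component of $\Sigma$ cut along a curve, not a pair of pants, and let $a$ be an essential simple arc in $Y$ with endpoints on $\partial Y$. Take a regular neighborhood of the union of $a$ and the boundary circles it meets. One of its boundary components $c$ is essential and non-peripheral in $Y$, and $\iota(c,u)\le 2\iota(a,u)$ for every multicurve $u$ in $Y$.

\subsection{Curve counting}\label{subsec counting}
Let $Y$ be a connected oriented surface of finite type and negative Euler characteristic with $d=\dim\ML(Y)\ge 2$, and let $\PMap(Y)$ be its pure mapping class group. The Thurston measure $\FM_{\Thu}$ on $\ML(Y)$ is invariant and homogeneous of degree $d$. By theorems of Masur \cite{Masur ue,Masur ergodic}, it is ergodic under $\PMap(Y)$ and almost every lamination is generic.

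Fix a filling system $\eta$ on $Y$ consisting of $p$ curves of weight $1$. Let $\CC$ be the set of geodesic currents on $Y$ which are sums of $p$ measured laminations. It is a closed invariant cone which contains $\ML(Y)$ and the orbit of $\eta$. The form $\iota$ is continuous on $\CC\times\CC$, the elements of $\CC$ without self-intersections are the measured laminations, and
$$\CP=\{\xi\in\CC\text{ with }\iota(\eta,\xi)=1\}$$
is compact and metrizable. Let $\FP$ be the probability measure on $\CP$ for which $\FP(U)$ is proportional to $\FM_{\Thu}([0,1]\cdot U)$. It has no atoms. We need the following form of Mirzakhani's counting theorems \cite{Mirzakhani simple,Mirzakhani general}. Since $\eta$ has finite stabilizer, summing over the group rather than over the orbit only affects the constant.

\begin{thm*}[{Erlandsson--Souto \cite[Theorem 8.1]{ES book}}]
There is $c>0$ with
\begin{equation}\label{eq ES}
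\lim_{L\to\infty}\frac 1{L^d}\sum_{\psi\in\PMap(Y)}\delta_{\frac 1L\psi\eta}=c\cdot\FM_{\Thu}
\end{equation}
in the weak-*-topology on Radon measures on $\CC$.
\end{thm*}

\subsection{Markings}
Set $n=h/2$. A {\em marking} $(\alpha_i,\alpha_i^*)$ is an ordered pants decomposition $\alpha_1,\dots,\alpha_n$ together with curves $\alpha_i^*$ such that $\alpha_i^*$ is disjoint from $\alpha_j$ for $j\neq i$ and meets $\alpha_i$ the least possible positive number of times, which is $1$ or $2$. There are finitely many markings up to the action of $\Map(\Sigma)$.

An integral multicurve $u$ is determined by its Dehn--Thurston coordinates $m_i(u)=\iota(u,\alpha_i)$ and $t_i(u)\in\BZ$ with respect to a marking \cite[\S 1.2]{PH}. If $m_i(u)=0$, then $t_i(u)$ is the weight of $\alpha_i$ in $u$. The number $\iota(u,\alpha_i^*)$ is a continuous homogeneous function of $t_i,m_1,\dots,m_n$ alone, and it is positive if $t_i\neq 0$ and all $m_j$ vanish. Therefore
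\begin{equation}\label{eq DT}
\vert t_i(u)\vert\lesssim\iota(u,\alpha_i^*)+\sum_j\iota(u,\alpha_j).
\end{equation}

\begin{lem}\label{lem basic}
Let $(\alpha_i,\alpha_i^*)$ be a marking.
\begin{enumerate}
\item If $1\le A_j\le B_i$ for all $i,j$, then the number of integral multicurves $u$ with $\iota(u,\alpha_i)\le A_i$ and $\iota(u,\alpha_i^*)\le B_i$ for all $i$ is $\lesssim\prod_iA_iB_i$. The same holds for a marking of $\Sigma$ cut along a curve.
\item If $(\beta_i)$ is an ordered pants decomposition and $B_i\ge\ell(\beta_i)$, then the number of $\phi\in\Map(\Sigma)$ with $\phi\alpha_i=\beta_i$ and $\ell(\phi\alpha_i^*)\le B_i$ for all $i$ is $\lesssim\prod_iB_i/\ell(\beta_i)$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim follows from \eqref{eq DT}. For the second, note that the mapping classes with $\phi\alpha_i=\beta_i$ for all $i$ form boundedly many cosets of the group generated by the $T_{\alpha_i}$. Suppose that $\phi$ and $\phi'=\phi\prod_iT_{\alpha_i}^{k_i}$ both satisfy the conditions. Then $\phi'\alpha_i^*=T_{\beta_i}^{k_i}\phi\alpha_i^*$, and \eqref{eq twist} gives $\vert k_i\vert\,\ell(\beta_i)\le 2B_i$.
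\end{proof}

\begin{lem}\label{lem family}
There is a finite set $\CF$ of markings such that for every non-zero $\xi\in\ML(\Sigma)$ some $(\gamma_i,\gamma_i^*)\in\CF$ has the following property: for each $i$, the pair $\gamma_i,\xi$ fills and $\iota(\gamma_i,\xi)\gtrsim\ell(\xi)$.
\end{lem}
\begin{proof}
Given $\xi$ with $\ell(\xi)=1$, take a pseudo-Anosov element whose attracting lamination is not a multiple of $\xi$. These two laminations fill. Applying a high power of the pseudo-Anosov element to any marking, we get a marking in which each $\gamma_i$ fills together with $\xi$, and in particular meets it. On a neighborhood of $\xi$ these pairs still fill and their intersection numbers are bounded away from $0$. Finitely many such neighborhoods cover $\{\ell=1\}$.
\end{proof}

\subsection{Flat surfaces}\label{subsec flat}
A filling system $\nu=\sum w_j\gamma_j$ determines a singular Euclidean structure $Z_\nu$ on $\Sigma$, by a construction which goes back to Thurston. Put the curves in general position with the least number of crossings. Replace each crossing of $\gamma_j$ and $\gamma_k$ by a rectangle whose sides transverse to $\gamma_j$ and $\gamma_k$ have lengths $w_j$ and $w_k$ respectively, and glue the rectangles as in the cell decomposition dual to the curves. The punctures are among the vertices. The area of $Z_\nu$ is $\frac 12\iota(\nu,\nu)$, and the rectangles along $\gamma_j$ form a cylinder with embedded interior, height $w_j$ and circumference $\iota(\nu,\gamma_j)$.

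Along any representative of a curve $c$, the height in this cylinder has total variation at least $w_j\iota(\gamma_j,c)$. The two heights in each rectangle are orthogonal coordinates, so $c$ has length at least $\iota(\nu,c)/\sqrt 2$. The two definitions of extremal length now give
\begin{equation}\label{eq ext}
w_j^2\Ext_{Z_\nu}(\gamma_j)\le\iota(\nu,\nu),\qquad\iota(\nu,c)^2\le\iota(\nu,\nu)\Ext_{Z_\nu}(c).
\end{equation}

\begin{lem}\label{lem balanced}
For every $C_0$ there is $C$ with the following property. Let $\nu$ be a filling system with $\iota(\nu,\nu)\le C_0$. Any family of disjoint curves which have weight at least $1$ in $\nu$ is part of the pants decomposition of a marking $(\alpha_i,\alpha_i^*)$ with
$$\iota(\nu,\alpha_i)\le C\epsilon_i\quad\text{and}\quad\iota(\nu,\alpha_i^*)\le C/\epsilon_i$$
for suitable $\epsilon_1,\dots,\epsilon_n\in\{1,\frac 12,\frac 14,\dots\}$.
\end{lem}
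\begin{proof}
By \eqref{eq ext}, the given curves have bounded extremal length on $Z_\nu$. Extremal and hyperbolic length are comparable as long as one of them is bounded \cite{Maskit}, and disjoint curves of bounded hyperbolic length extend to a pants decomposition $(\alpha_i)$ of bounded length \cite[Chapter 5]{Buser}. Choose the curves $\alpha_i^*$ with bounded twisting. By Minsky's estimate \cite[Theorem 5.1]{Minsky}, the products $\Ext_{Z_\nu}(\alpha_i)\Ext_{Z_\nu}(\alpha_i^*)$ are then bounded. Take $\epsilon_i$ comparable to $\Ext_{Z_\nu}(\alpha_i)^{1/2}$ and apply the second inequality in \eqref{eq ext}.
\end{proof}

If $\nu$ consists of two curves, then $Z_\nu$ is a half-translation surface, and we can use the following result.

\begin{thm*}[{Vorobets \cite[Theorem 1.3]{Vorobets}}]
A translation surface of area $1$ contains a cylinder of closed geodesics, avoiding the singular and marked points, which has circumference at most $C$ and area at least $1/C$. The constant $C$ depends only on the total angle at these points.
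\end{thm*}

Passing to the holonomy double cover, with the preimages of all singularities and punctures marked, we get the same statement for half-translation structures on $\Sigma$, with $C$ depending only on $\Sigma$. By Gauss--Bonnet, the core of the cylinder is essential and non-peripheral.

\section{A mapping class and its inverse}\label{sec independence}
We keep the notation of Section \ref{subsec counting}. For $\psi\in\PMap(Y)$ set $\Vert\psi\Vert_Y=\iota(\eta,\psi\eta)=\Vert\psi^{-1}\Vert_Y$ and
$$\psi^+=\frac{\psi\eta}{\Vert\psi\Vert_Y}\in\CP,\qquad\psi^-=\frac{\psi^{-1}\eta}{\Vert\psi\Vert_Y}\in\CP.$$
We show that $\psi^+$ and $\psi^-$ become independent. This is a relative of the count in sectors in \cite{ABEM}, and the proof follows the three steps of \cite{ES}.

\begin{prop}\label{prop independence}
There is $c_Y>0$ with
$$\lim_{L\to\infty}\frac 1{L^d}\sum_{\psi\in\PMap(Y)}\delta_{(\psi^+,\ \psi^-,\ \frac 1L\Vert\psi\Vert_Y)}=c_Y\cdot\FP\otimes\FP\otimes t^{d-1}dt$$
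in the weak-*-topology on Radon measures on $\CP\times\CP\times\BR_{\ge 0}$.
\end{prop}

\begin{proof}
Set $B=\FM_{\Thu}(\{\iota(\eta,\cdot)\le 1\})$. Inversion preserves $\Vert\cdot\Vert_Y$, so \eqref{eq ES} implies that
\begin{equation}\label{eq marginal}
\frac 1{L^d}\sum_{\Vert\psi\Vert_Y\le L}\delta_{\psi^-}=\frac 1{L^d}\sum_{\Vert\psi\Vert_Y\le L}\delta_{\psi^+}\longrightarrow cB\cdot\FP.
\end{equation}
Consider on $\CC\times\CP$ the measures
$$n(L)=\frac 1{L^d}\sum_\psi\delta_{(\frac 1L\psi\eta,\ \psi^-)}.$$
Since $\CP$ is compact, \eqref{eq ES} shows that they subconverge along every sequence $L\to\infty$, and that each sublimit $\FN$ projects to $c\cdot\FM_{\Thu}$ on $\CC$.

We claim that $\FN$ is invariant when $\PMap(Y)$ acts on the first factor only. Fix $\theta\in\PMap(Y)$, a metric on $\CP$ and $\epsilon>0$. Call $\psi$ {\em bad} if $\psi^-$ and $(\theta\psi)^-$ are at distance at least $\epsilon$. Let $K\subset\CP$ be the compact set of all limits $\xi=\lim\psi_i^-$, where the $\psi_i$ are distinct and bad. For such a sequence we may assume that $(\theta\psi_i)^-$ tends to some $\xi'\neq\xi$. Since $\Vert\psi_i\Vert_Y$ and $\Vert\theta\psi_i\Vert_Y$ tend to infinity, we have
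$$\iota(\xi,\xi')=\lim_i\frac{\iota(\eta,\theta^{-1}\eta)}{\Vert\psi_i\Vert_Y\Vert\theta\psi_i\Vert_Y}=0,$$
and likewise $\iota(\xi',\xi')=0$. Thus $\xi$ is not a generic lamination, and $\FP(K)=0$. Every neighborhood of $K$ contains $\psi^-$ for all but finitely many bad $\psi$. By \eqref{eq marginal}, only $o(L^d)$ elements with $\Vert\psi\Vert_Y\le L$ are bad.

Now let $f$ be continuous with compact support on $\CC\times\CP$. Since $f$ is uniformly continuous and $\epsilon$ was arbitrary, we get
\begin{align*}
\int f(\theta\lambda,\xi)\,dn(L)(\lambda,\xi)&=\frac 1{L^d}\sum_\psi f\left(\tfrac 1L\theta\psi\eta,(\theta\psi)^-\right)+o(1)\\
&=\int f\,dn(L)+o(1).
\end{align*}
This proves the claim.

For a Borel set $U\subset\CP$, the measure $V\mapsto\FN(V\times U)$ is therefore invariant and bounded above by $c\cdot\FM_{\Thu}$. By ergodicity it equals $\FQ(U)\cdot\FM_{\Thu}$ for some number $\FQ(U)$. It follows that $\FQ$ is a measure and that $\FN=\FM_{\Thu}\otimes\FQ$.

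Finally, the boundary of $\{\iota(\eta,\cdot)\le 1\}\times\CP$ is $\FN$-null. Restricting to this set and projecting to $\CP$, we get from \eqref{eq marginal} that $B\cdot\FQ=cB\cdot\FP$. All sublimits thus agree, and $n(L)\to c\cdot\FM_{\Thu}\otimes\FP$. In polar coordinates on $\CC$ this is the statement of the proposition.
\end{proof}

\section{The stabilizer of a curve}\label{sec stabilizer}
In this section we fix a curve $\alpha$, and implicit constants may depend on it. As in the introduction, $Y_1,\dots,Y_k$ are the components of $\Sigma\setminus\alpha$ other than pairs of pants. Since $h\ge 4$ we have $k\in\{1,2\}$, and $\sum d_j=h-2$. We denote by $\eta_j,\CP_j,\FP_j$ the objects attached to $Y_j$ in Section \ref{subsec counting}, and we regard currents on $Y_j$ as currents on $\Sigma$.

Let $\Stab_0(\alpha)$ be the finite index subgroup of $\Stab(\alpha)$ which preserves the orientation of $\alpha$ and fixes each puncture. Cutting along $\alpha$ gives a central extension
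$$1\to\langle T_\alpha\rangle\to\Stab_0(\alpha)\to\prod_j\PMap(Y_j)\to 1,$$
see \cite[Proposition 3.20]{FM}. We write $(\psi_j)_j$ for the image of $\phi$. The next lemma accounts for the twisting about $\alpha$. It is a variation on the estimates in \cite[\S 3]{Minsky}.

\begin{lem}\label{lem twisting}
There are a function $\tau:\Stab_0(\alpha)\to\BR$ with $\tau(T_\alpha\phi)=\tau(\phi)+1$ and a continuous homogeneous function $\kappa:\ML(\Sigma)\to\BR_{\ge 0}$ such that
\begin{equation}\label{eq collar}
\big\vert\,\kappa(\phi\nu)-\vert\tau(\phi)\vert\,\iota(\alpha,\nu)\,\big\vert\lesssim\ell(\nu)
\end{equation}
for all $\phi\in\Stab_0(\alpha)$ and $\nu\in\ML(\Sigma)$. If $\iota(\alpha,\zeta)=0$, then $\kappa(\zeta)$ is the weight of $\alpha$ in $\zeta$.
\end{lem}
\begin{proof}
Fix a complete hyperbolic metric of finite area on $\Sigma$ in which $\alpha$ has length $1$, and a lift $\tilde\alpha\subset\mathbb H^2$. Orthogonal projection identifies each of the two components of $\partial\mathbb H^2\setminus\partial\tilde\alpha$ with $\tilde\alpha\cong\BR$. A lift of $\phi$ fixing the endpoints of $\tilde\alpha$ induces on these components increasing homeomorphisms $f_+,f_-$ of $\BR$ which commute with $x\mapsto x+1$. Let
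$$\tau(\phi)=\rot(f_+)-\rot(f_-)$$
be the difference of their translation numbers. It does not depend on the lift. One lift of $T_\alpha$ is the identity on the complementary region adjacent to $\tilde\alpha$ on one side, and is the unit translation on the adjacent region on the other side. With a suitable choice of signs we thus have $\tau(T_\alpha)=1$. The lifts of $T_\alpha$ and $\phi$ commute, and hence $\tau(T_\alpha\phi)=\tau(\phi)+1$.

Let $N$ be the collar about $\alpha$ of half the standard width, and let $\kappa(\nu)$ be the hyperbolic length of $\nu$ inside $N$. This function is continuous because no lamination has positive length in $\partial N$. Each passage through $N$ of a leaf other than $\alpha$ crosses $\alpha$, which proves the last assertion.

Let now $\nu\neq\alpha$ be a curve. Each of its $\iota(\alpha,\nu)$ passages through $N$ lifts to a geodesic crossing $\tilde\alpha$, with endpoints $x_+,x_-\in\BR$, and the passage has length $\vert x_+-x_-\vert+O(1)$. The corresponding passage of $\phi\nu$ has endpoints $f_\pm(x_\pm)$. Since $\vert f_\pm(x)-x-\rot(f_\pm)\vert\le 1$, its length is $\vert\tau(\phi)\vert+O(1+\vert x_+-x_-\vert)$. Summing over the passages, we bound the left side of \eqref{eq collar} by a constant times $\kappa(\nu)+\iota(\alpha,\nu)\lesssim\ell(\nu)$. The general case follows by homogeneity and density.
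\end{proof}

Set $\Omega=\prod_j(\CP_j\times\CP_j\times\BR_{\ge 0})\times\BR$. We denote its points by $\omega=((\lambda_j,\mu_j,t_j)_j,s)$ and call $\omega$ {\em generic} if all $\lambda_j$ and $\mu_j$ are generic laminations of $Y_j$. In that case $\BD(\omega)$ will stand for the map \eqref{eq model}. For $\phi\in\Stab_0(\alpha)$ let
$$\omega_L(\phi)=\left(\left(\psi_j^+,\psi_j^-,\tfrac 1L\Vert\psi_j\Vert_{Y_j}\right)_j,\ \tfrac 1L\tau(\phi)\right)\in\Omega.$$

\begin{lem}\label{lem limit map}
We have $\Vert\phi\Vert\asymp\vert\tau(\phi)\vert+\sum_j\Vert\psi_j\Vert_{Y_j}$ for $\phi\in\Stab_0(\alpha)$. Moreover, if $L_i\to\infty$ and $\omega_{L_i}(\phi_i)$ tends to a generic point $\omega$, then $\frac 1{L_i}\phi_i\to\BD(\omega)$ uniformly on compact sets.
\end{lem}
\begin{proof}
Suppose first only that $L_i\to\infty$, that $\Vert\phi_i\Vert=O(L_i)$, and that $\omega_{L_i}(\phi_i)$ tends to some $\omega\in\Omega$. If $\nu_i\to\nu$ in $\ML(\Sigma)$, then the sequence $\frac 1{L_i}\phi_i\nu_i$ is bounded by \eqref{eq stretch}. Each of its accumulation points $\zeta$ satisfies
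\begin{equation}\label{eq four}
\begin{aligned}
\iota(\alpha,\zeta)&=0,&\qquad\iota(\eta_j,\zeta)&=t_j\,\iota(\mu_j,\nu),\\
\iota(\lambda_j,\zeta)&=0,&\kappa(\zeta)&=\vert s\vert\,\iota(\alpha,\nu).
\end{aligned}
\end{equation}
The identities on the left hold because $\iota(\alpha,\phi_i\nu_i)=\iota(\alpha,\nu_i)$ and $\iota(\phi_i\eta_j,\phi_i\nu_i)=\iota(\eta_j,\nu_i)$ are bounded. Those on the right follow from $\iota(\eta_j,\phi_i\nu_i)=\iota(\phi_i^{-1}\eta_j,\nu_i)$ and from \eqref{eq collar}. In particular, $\zeta$ is the sum of $\kappa(\zeta)\cdot\alpha$ and of measured laminations in the $Y_j$.

We turn to the first assertion. The bound $\Vert\psi_j\Vert_{Y_j}\lesssim\Vert\phi\Vert$ follows from \eqref{eq stretch}. So does $\vert\tau(\phi)\vert\lesssim\Vert\phi\Vert$, once we apply \eqref{eq collar} to a fixed curve crossing $\alpha$. If the reverse bound failed, there would be a sequence as above with $L_i=\Vert\phi_i\Vert$ and with $s=0$ and all $t_j=0$. By \eqref{eq four} we would have $\frac 1{L_i}\phi_i\nu\to 0$ for each component $\nu$ of $\sigma$. This contradicts $\ell(\phi_i\sigma)=L_i$.

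In the situation of the second assertion we now know that $\Vert\phi_i\Vert=O(L_i)$, so \eqref{eq four} applies. Since $\lambda_j$ is generic, the part of $\zeta$ in $Y_j$ is a multiple of $\lambda_j$. Since $\iota(\eta_j,\lambda_j)=1$, the coefficient is $t_j\iota(\mu_j,\nu)$. Hence $\frac 1{L_i}\phi_i\nu_i\to\BD(\omega)(\nu)$ whenever $\nu_i\to\nu$, which is equivalent to uniform convergence on compact sets.
\end{proof}

Consider on $\Omega$ the measure
$$\FW=\bigotimes_j\left(c_{Y_j}\cdot\FP_j\otimes\FP_j\otimes t_j^{d_j-1}dt_j\right)\otimes ds,$$
for which almost every point is generic. Write $\Stab(\alpha)$ as a finite disjoint union of cosets $\Stab_0(\alpha)\rho$, and define
\begin{equation}\label{eq malpha}
\FM_\alpha=\sum_\rho\big(\omega\mapsto\BD(\omega)\circ\rho\big)_*\FW.
\end{equation}
This measure is non-zero and homogeneous of degree $1+\sum d_j=h-1$.

\begin{prop}\label{prop stabilizer}
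The measure $\FM_\alpha$ is carried by $\CE$, is finite on bounded sets, and satisfies
$$\FM_\alpha=\lim_{L\to\infty}\frac 1{L^{h-1}}\sum_{\phi\in\Stab(\alpha)}\delta_{\frac 1L\phi}.$$
In particular it does not depend on the choices made in its definition.
\end{prop}
\begin{proof}
Precomposition with $\rho$ is a homeomorphism of $\CE$ which preserves boundedness, so it suffices to treat $\Stab_0(\alpha)$. When $\phi$ ranges over the elements with given image $(\psi_j)_j$, the number $\tau(\phi)$ ranges bijectively over a translate of $\BZ$. Proposition \ref{prop independence} and the uniform convergence of Riemann sums therefore give
$$\frac 1{L^{h-1}}\sum_{\phi\in\Stab_0(\alpha)}\delta_{\omega_L(\phi)}\longrightarrow\FW.$$
In particular $\FW$-almost every $\omega$ is a limit as in Lemma \ref{lem limit map}, and hence $\BD(\omega)\in\CE$.

Let $f\ge 0$ be a bounded continuous function on $\CE$ with bounded support, and set $W=\{\vert s\vert,t_1,\dots,t_k\le M\}\subset\Omega$. By Lemma \ref{lem limit map}, if $M$ is large then $\omega_L(\phi)\in W$ whenever $f(\frac 1L\phi)\neq 0$. Consider on the compact space $W\times[0,\sup f]$ the measures
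$$\frac 1{L^{h-1}}\sum_{\omega_L(\phi)\in W}\delta_{(\omega_L(\phi),\ f(\frac 1L\phi))}.$$
Every sublimit projects to $\FW\vert_W$. Each point $(\omega,y)$ of its support is a limit of atoms, so Lemma \ref{lem limit map} gives $y=f(\BD(\omega))$ if $\omega$ is generic. Integrating the second coordinate we obtain
$$\frac 1{L^{h-1}}\sum_{\phi\in\Stab_0(\alpha)}f\left(\tfrac 1L\phi\right)\longrightarrow\int_Wf\circ\BD\ d\FW.$$
As this holds for all large $M$, the integral equals $\int_\Omega f\circ\BD\ d\FW$.
\end{proof}

Different stabilizers overlap only in a negligible set:

\begin{lem}\label{lem only}
The number of $\phi\in\Stab(\alpha)$ with $\Vert\phi\Vert\le L$ which have a periodic curve other than $\alpha$ is $o(L^{h-1})$.
\end{lem}
\begin{proof}
Define a continuous homogeneous function on $\CE$ by
$$\Theta(A)=\min_\zeta\big(\ell(A\zeta)+\iota(\zeta,A\sigma)\big),$$
where $\zeta$ ranges over the compact set of elements of $\prod_j\ML(Y_j)$ with $\ell(\zeta)=1$.

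An element $\phi$ as in the statement has a periodic curve $\gamma$ which is non-peripheral in some $Y_j$. Indeed, if a periodic curve crosses $\alpha$, then its arcs in $Y_1$ are periodic up to isotopy, and so are the curves obtained from them by surgery. Choose $\gamma$ to be longest in its $\phi$-orbit. Then
$$\Theta(\phi)\le\frac{\ell(\phi\gamma)+\ell(\phi^{-1}\gamma)}{\ell(\gamma)}\le 2,$$
and so $\Theta(\frac 1L\phi)\le\frac 2L$. By Proposition \ref{prop stabilizer} it suffices to prove that $\Theta>0$ almost everywhere for $\FM_\alpha$.

Let $A=\BD(\omega)\circ\rho$ with $\omega$ generic and all $t_j>0$. If $\iota(\zeta,A\sigma)=0$, then $\zeta$ is a combination of the $\lambda_j$. If also $A\zeta=0$, then $\rho\lambda_j$ is a multiple of $\mu_i$ for some $i,j$. This happens only on a null set, since $\lambda_j$ and $\mu_i$ are independent and $\FP_i$ has no atoms.
\end{proof}

\section{Counting almost invariant curves}\label{sec almost}
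From now on all estimates are uniform over the curves involved. This section is devoted to the following bounds.

\begin{prop}\label{prop almost}
Let $C_0\ge 1$, $S\ge 2$, $H\ge 1$ and $1\le D\le S$. Consider the pairs $(\phi,\beta)$ formed by a mapping class with $\Vert\phi\Vert\le S^2$ and a curve with $D\le\ell(\beta)<2D$. With implicit constants depending on $C_0$:
\begin{enumerate}
\item The number of pairs with $\phi\beta=\beta$ is $\lesssim S^{2h-2}/D$.
\item The number of pairs for which $\beta$ and $\phi\beta$ are distinct and disjoint, and $\ell(\beta),\ell(\phi^{\pm 1}\beta)\le C_0S/H$, is $\lesssim S^{2h-2}\log(S)/(DH)$.
\item The number of pairs with $\iota(\beta,\phi\beta)\le C_0$ and $\ell(\phi^{\pm 1}\beta)\le C_0S$ is $\lesssim S^{2h-1}/D^2$.
\end{enumerate}
\end{prop}

We need three lemmas. The first one transfers Lemma \ref{lem basic}(1) from multicurves to mapping classes. Boxes of this kind are used in \cite{ABEM,EM} to count in the thin part of Teichm\"uller space.

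\begin{lem}\label{lem box}
Let $(\alpha_i,\alpha_i^*)$ be a marking and suppose that $1\le A_j\le B_i$ for all $i,j$. The number of $a\in\Map(\Sigma)$ with $\ell(a\alpha_i)\le A_i$ and $\ell(a\alpha_i^*)\le B_i$ for all $i$ is $\lesssim\prod_iA_iB_i$. In particular, for $S\ge 1$ there are $\lesssim S^h$ elements with $\Vert a\Vert\le S$.
\end{lem}
\begin{proof}
Given $a$, let $\xi$ be a longest component of $a\sigma$, so that $\ell(\xi)\gtrsim\Vert a\Vert$. Let $(\gamma_i,\gamma_i^*)\in\CF$ be provided by Lemma \ref{lem family} for $\xi$. For each $i$ we have
$$\ell(a^{-1}\gamma_i)=\iota(a\sigma,\gamma_i)\ge\iota(\xi,\gamma_i)\gtrsim\Vert a\Vert\gtrsim\ell(a^{-1}\gamma_i^*).$$
By Lemma \ref{lem basic}(2) and the finiteness of $\CF$, the integral multicurve $u=\sum_ia^{-1}\gamma_i$ determines $a$ up to boundedly many possibilities. For every curve $c$ we have $\iota(u,c)=\sum_i\iota(\gamma_i,ac)\lesssim\ell(ac)$. Hence Lemma \ref{lem basic}(1) leaves $\lesssim\prod_iA_iB_i$ possibilities for $u$. The last assertion follows from \eqref{eq stretch}.
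\end{proof}

The decay in $D$ comes from the next lemma, which needs $h\ge 4$. The components of a multicurve in $\Sigma\setminus\beta$ are understood to be different from $\beta$.

\begin{lem}\label{lem disjoint}
If $\beta$ is a curve and $S\ge\ell(\beta)$, then the number of integral multicurves $u$ in $\Sigma\setminus\beta$ with $\ell(u)\le S$ is $\lesssim S^{h-2}/\ell(\beta)$.
\end{lem}
\begin{proof}
Lemma \ref{lem family} gives a curve $\gamma$, from a fixed finite set, which fills together with $\beta$ and satisfies $\iota(\gamma,\beta)\gtrsim\ell(\beta)$. Let $Y$ be $\Sigma$ cut along $\beta$. The arcs of $\gamma$ in $Y$ fall into boundedly many isotopy classes $a_1,\dots,a_m$, with multiplicities $w_j\ge 1$. For $u$ as in the statement we have
\begin{equation}\label{eq arcs}
\sum_jw_j\,\iota(a_j,u)\le\iota(\gamma,u)\lesssim S.
\end{equation}
Some component of $Y$ is not a pair of pants, and it contains at least half of the $\iota(\gamma,\beta)$ arcs. We may thus assume that $a_1$ lies in it and that $w_1\gtrsim\ell(\beta)$. Let $c$ be a curve obtained from $a_1$ by the surgery of Section \ref{subsec laminations}. Then $\iota(c,u)\lesssim S/\ell(\beta)$.

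There are finitely many configurations $(Y,a_1,\dots,a_m,c)$ up to homeomorphism. For each of them, fix a marking of $Y$ which has $c$ as a pants curve. The arcs cut $Y$ into disks and once-punctured disks, so each curve $c'$ of this marking is homotopic into $\partial Y\cup\bigcup a_j$, running boundedly many times along the arcs. Hence $\iota(c',u)\lesssim\sum_j\iota(a_j,u)\lesssim S$ by \eqref{eq arcs}. We can now apply Lemma \ref{lem basic}(1) to $Y$, with one of the $h-2$ bounds of order $S/\ell(\beta)$ and the others of order $S$.
\end{proof}

Given a marking, $S\ge 1$ and $\vec\epsilon\in(0,1]^n$, set
$${\bf B}(S,\vec\epsilon)=\{a\in\Map(\Sigma)\text{ with }\ell(a\alpha_i)\le S\epsilon_i\text{ and }\ell(a\alpha_i^*)\le S/\epsilon_i\text{ for all }i\}.$$

\begin{lem}\label{lem coset}
For every curve $\beta$ we have
$$\vert\{b\in{\bf B}(S,\vec\epsilon)\text{ with }b\alpha_1=\beta\}\vert\lesssim\frac{S^{h-1}}{\ell(\beta)^2}\prod_i\frac 1{\epsilon_i}.$$
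\end{lem}
\begin{proof}
The curves $\beta_i=b\alpha_i$ form a pants decomposition with $\beta_1=\beta$ and $\ell(\beta_i)\le S$ for all $i$. By Lemma \ref{lem basic}(2), the number to be estimated is
$$\lesssim\left(\prod_i\frac 1{\epsilon_i}\right)\cdot\frac S{\ell(\beta)}\cdot\sum_{(\beta_2,\dots,\beta_n)}\ \prod_{i\ge 2}\frac S{\ell(\beta_i)},$$
where we sum over such pants decompositions. The last product is comparable to the number of integral multicurves $\sum_{i\ge 2}k_i\beta_i$ with $1\le k_i\le S/\ell(\beta_i)$. These multicurves lie in $\Sigma\setminus\beta$, have length at most $nS$, and determine $(\beta_2,\dots,\beta_n)$ up to order. By Lemma \ref{lem disjoint} the sum is $\lesssim S^{h-2}/\ell(\beta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop almost}]
Set $H=S/D$ in case (1) and $H=1$ in case (3). To a pair $(\phi,\beta)$ we associate the filling system
$$\nu=\frac 1S(\sigma+\phi\sigma)+H(\beta+\phi\beta).$$
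Expanding bilinearly, and using that $\iota(\phi\sigma,\beta)=\ell(\phi^{-1}\beta)$, we see that $\iota(\nu,\nu)\lesssim 1$ in all three cases.

Fix a finite list of markings containing one from each mapping class group orbit. By Lemma \ref{lem balanced} there are a marking $(\alpha_i,\alpha_i^*)$ in the list, a vector $\vec\epsilon\in\{1,\frac 12,\frac 14,\dots\}^n$ and $a\in\Map(\Sigma)$ with
\begin{equation}\label{eq adapted}
\begin{gathered}
\iota(\nu,a\alpha_i)\le C\epsilon_i\ \text{ and }\ \iota(\nu,a\alpha_i^*)\le C/\epsilon_i\ \text{ for all }i,\\
a\alpha_1=\phi\beta,\ \text{ and in case (2) also }\ a\alpha_2=\beta.
\end{gathered}
\end{equation}
Here $C\ge 2$ depends only on $C_0$. If we triple $C$, then by \eqref{eq twist} the same conditions hold for all the elements $a\prod_iT_{\alpha_i}^{k_i}$ with $0\le k_i<\epsilon_i^{-2}$. For a suitable marking and a suitable $\vec\epsilon$, each pair $(\phi,\beta)$ thus belongs to at least $\prod_i\epsilon_i^{-2}$ triples $(\phi,\beta,a)$ satisfying \eqref{eq adapted}.

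We now fix the marking and $\vec\epsilon$ and count these triples. Set $b=\phi^{-1}a$ and $\gamma=a^{-1}\beta$. Since $\nu$ contains both $\frac 1S\sigma$ and $\frac 1S\phi\sigma$, we get from \eqref{eq adapted} that
$$a,b\in{\bf B}(CS,\vec\epsilon)\quad\text{and}\quad b\alpha_1=\beta=a\gamma.$$
The triple is determined by $a$ and $b$. If there is any triple at all, then
\begin{equation}\label{eq range}
\epsilon_i\ge\frac 1{CS}\ \text{ for all }i,\qquad\frac D{CS}\le\epsilon_1\le\frac CH,
\end{equation}
because $\ell(a\alpha_i)\ge 1$, $\ell(b\alpha_1)\ge D$ and $\iota(\nu,a\alpha_1^*)\ge H$.

There are boundedly many possibilities for $\gamma$. Indeed, since $H\ge 1$ we have $\iota(\gamma,\alpha_i)\le C\epsilon_i\le C$ and $\iota(\gamma,\alpha_i^*)\le C/\epsilon_i$. If $\gamma$ meets $\alpha_i$, then $\epsilon_i\ge 1/C$, and $t_i(\gamma)$ is bounded by \eqref{eq DT}. Otherwise $t_i(\gamma)\in\{0,1\}$ because $\gamma$ is a single curve.

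Once $\gamma$ and $a$ are chosen, the curve $\beta$ is known, and Lemma \ref{lem coset} bounds the number of choices for $b$. Let $M$ be the number of choices for $a$. Dividing the number of triples by $\prod_i\epsilon_i^{-2}$, we find that the number of pairs $(\phi,\beta)$ assigned to our marking and to $\vec\epsilon$ is
\begin{equation}\label{eq pairs}
\lesssim M\cdot\frac{S^{h-1}}{D^2}\prod_i\epsilon_i.
\end{equation}
Lemma \ref{lem box} gives $M\le\vert{\bf B}(CS,\vec\epsilon)\vert\lesssim S^h$. The sum of $\prod_i\epsilon_i$ over all $\vec\epsilon$ is finite, and this proves (3).

Set $j=1$ in case (1) and $j=2$ in case (2). Then $a\alpha_j=\beta$ has length at most $2D$, and Lemma \ref{lem box} with $A_j=2D$ gives the better bound $M\lesssim S^{h-1}D/\epsilon_j$. Now \eqref{eq pairs} becomes
$$\lesssim\frac{S^{2h-2}}D\prod_{i\neq j}\epsilon_i.$$
It remains to sum over the vectors $\vec\epsilon$ allowed by \eqref{eq range}. In case (1) we have $\epsilon_1\asymp D/S$, so $\epsilon_1$ takes boundedly many values and the sum of the products is bounded. In case (2) there are $\lesssim\log S$ values of $\epsilon_2$, and $\epsilon_1\le C/H$, so the sum of the products is $\lesssim\log(S)/H$.
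\end{proof}

\section{Reducing curves are usually short}\label{sec short}
We can now show that finitely many stabilizers contain most of $\CN$.

\begin{prop}\label{prop tight}
For all $L\ge 2$ and $D\ge 1$, the number of $\phi\in\CN$ with $\Vert\phi\Vert\le L$ which fix no curve $\alpha$ with $\ell(\alpha)\le D$ is
$$\lesssim L^{h-1}\left(\frac 1D+\frac{\log L}{L^{1/(4h+4)}}\right).$$
\end{prop}

The missing ingredient is an analogue of Dirichlet's approximation theorem. Marchese, Trevi\~no and Weil \cite{MTW} used Vorobets' theorem to prove one for directions on a fixed translation surface, and wide annuli are used to bound intersection numbers in \cite{Bowditch}. We combine the two ideas.

\begin{lem}\label{lem dirichlet}
For every curve $\alpha$ and every $Q\ge 1$ there is a curve $\beta$ with $\ell(\beta)\lesssim Q$ such that
$$\iota(\beta,c)\lesssim\frac 1Q\,\iota(\sigma,c)+\frac{\ell(\beta)}{\ell(\alpha)}\,\iota(\alpha,c)$$
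for every curve $c$.
\end{lem}
\begin{proof}
Lemma \ref{lem family} gives a curve $\gamma$, from a fixed finite set, which fills together with $\alpha$ and satisfies $I=\iota(\gamma,\alpha)\asymp\ell(\alpha)$. For $t>0$ let $Z_t$ be the half-translation surface associated to
$$\nu_t=\frac 1t\,\gamma+\frac tI\,\alpha.$$
It has area $1$, its vertical and horizontal foliations are the two summands of $\nu_t$, and the surfaces $Z_t$ are related by area preserving affine maps.

By Vorobets' theorem, $Z_Q$ contains a cylinder of area $\gtrsim 1$ and circumference $\lesssim 1$. Let $\beta$ be its core. Flat geodesics realize the intersection numbers with both foliations, so in $Z_t$ the cylinder has circumference comparable to $\iota(\nu_t,\beta)$. Taking $t=Q$ we get $\iota(\gamma,\beta)\lesssim Q$ and $\iota(\alpha,\beta)/I\lesssim 1/Q$.

Set $p=\max\{1,\iota(\gamma,\beta)\}$, so that $p\lesssim Q$ and $p\lesssim\ell(\beta)$, and take $t=\sqrt{pQ}$. In $Z_t$ the cylinder has circumference $\lesssim p/t+t/Q=2\sqrt{p/Q}$, and hence height $\gtrsim\sqrt{Q/p}$. Every representative of a curve $c$ crosses the cylinder at least $\iota(\beta,c)$ times, and the infimum of the lengths of these representatives is at most $\iota(\nu_t,c)$. Therefore
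$$\iota(\beta,c)\lesssim\sqrt{\frac pQ}\cdot\iota(\nu_t,c)=\frac 1Q\,\iota(\gamma,c)+\frac pI\,\iota(\alpha,c).$$
This implies the desired inequality, since $\iota(\gamma,c)\lesssim\iota(\sigma,c)$. Summing the last display over the components $c$ of $\sigma$, we also get $\ell(\beta)\lesssim 1+p\lesssim Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop tight}]
We may assume that $L$ is large. Set
$$S=\sqrt L,\qquad H=S^{1/(2h+2)},\qquad Q=SH.$$
We have to bound the number of elements in question by a constant times $S^{2h-2}(1/D+\log(S)/H)$.

We first claim that, with $\lesssim S^{2h-2}/H$ exceptions, every $\phi\in\CN$ admits a curve $\alpha$ with
\begin{equation}\label{eq alpha}
\ell(\phi^{\pm 1}\alpha)\le\ell(\alpha)\quad\text{and}\quad\iota(\alpha,\phi\alpha)\lesssim\frac{\ell(\alpha)^2}{Q^2}.
\end{equation}
If $\phi$ is reducible, take a longest component of an invariant multicurve. Otherwise $\phi$ has finite order. There are finitely many conjugacy classes of such elements, so $\phi=a\theta a^{-1}$ with $\theta$ in a fixed finite set. Let $\alpha$ be longest among the components of the systems $a\theta^i\sigma$, $i\in\BZ$. These curves are permuted by $\phi$, which gives the first inequality in \eqref{eq alpha}. We also have $\iota(\alpha,\phi\alpha)\lesssim 1$, which gives the second one if $\ell(\alpha)\ge Q$. If instead $\ell(\alpha)<Q$, then $\Vert a\Vert\lesssim Q$. By Lemma \ref{lem box} this accounts for $\lesssim Q^h\le S^{h+1}/H\le S^{2h-2}/H$ elements, and the claim follows.

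Let now $\Vert\phi\Vert\le S^2$, let $\alpha$ satisfy \eqref{eq alpha}, and let $\beta$ be given by Lemma \ref{lem dirichlet}. Thus $\iota(\beta,\cdot)\lesssim\iota(\xi,\cdot)$ for the system
$$\xi=\frac 1Q\,\sigma+\frac{\ell(\beta)}{\ell(\alpha)}\,\alpha.$$
From \eqref{eq alpha} and $\ell(\beta)\lesssim Q$ we obtain
\begin{align}
\ell(\phi^{\pm 1}\beta)&=\iota(\beta,\phi^{\mp 1}\sigma)\lesssim\iota(\xi,\phi^{\mp 1}\sigma)\le\frac SH+\ell(\beta),\label{eq image}\\
\iota(\beta,\phi\beta)&\lesssim\iota(\xi,\phi\xi)\lesssim\frac{S^2}{Q^2}+\frac{\ell(\beta)}Q+\frac{\ell(\beta)^2}{Q^2}\lesssim\frac 1{H^2}+\frac{\ell(\beta)}Q.\label{eq cross}
\end{align}

Suppose first that $\ell(\beta)>S/H$. By \eqref{eq image} and \eqref{eq cross} we can apply Proposition \ref{prop almost}(3) with a constant multiple of $Q$ in place of $S$. Summing over the dyadic ranges of $\ell(\beta)$, we see that the number of such $\phi$ is
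$$\lesssim Q^{2h-1}\cdot\frac{H^2}{S^2}=S^{2h-3}H^{2h+1}=\frac{S^{2h-2}}H.$$

Suppose now that $\ell(\beta)\le S/H$. Then $\ell(\phi^{\pm 1}\beta)\lesssim S/H$ and $\iota(\beta,\phi\beta)\lesssim H^{-2}$. Since $L$ is large, the integer $\iota(\beta,\phi\beta)$ vanishes. Summing Proposition \ref{prop almost}(2) over dyadic ranges, we get that $\phi\beta\neq\beta$ for $\lesssim S^{2h-2}\log(S)/H$ elements $\phi$.

All remaining elements fix $\beta$. If they fix no curve of length at most $D$, then $D<\ell(\beta)\le S$. By Proposition \ref{prop almost}(1), summed over dyadic ranges, there are $\lesssim S^{2h-2}/D$ of them.
\end{proof}

\section{Proofs of the main theorems}\label{sec main}
We begin with the convergence of the measures $m(L)$, from which the counting statements will follow.

\begin{named}{Theorem \ref{main}}
The measure $\FM=\sum_\alpha\FM_\alpha$, where $\alpha$ ranges over all curves in $\Sigma$, is finite on bounded subsets of $\CE$, and $\lim_{L\to\infty}m(L)=\FM$.
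\end{named}
\begin{proof}
Each $\FM_\alpha$ is homogeneous of positive degree and finite on bounded sets, so the level sets of $\Vert\cdot\Vert$ are null. By Proposition \ref{prop stabilizer},
$$\FM_\alpha(\{\Vert\cdot\Vert\le 1\})=\lim_{L\to\infty}\frac{\vert\{\phi\in\Stab(\alpha)\text{ with }\Vert\phi\Vert\le L\}\vert}{L^{h-1}}.$$
By Proposition \ref{prop almost}(1), the sum of these numbers over the finitely many curves with $D\le\ell(\alpha)<2D$ is $\lesssim 1/D$. Hence
\begin{equation}\label{eq tail}
\sum_{\ell(\alpha)\ge D}\FM_\alpha(\{\Vert\cdot\Vert\le 1\})\lesssim\frac 1D
\end{equation}
for all $D\ge 1$. By homogeneity, $\FM$ is finite on bounded sets.

Let $f$ be a bounded continuous function on $\CE$ with bounded support, and fix $D\ge 1$. Every $\Stab(\alpha)$ is contained in $\CN$. Proposition \ref{prop tight} controls the elements of $\CN$ which lie in none of the finitely many stabilizers with $\ell(\alpha)\le D$, and Lemma \ref{lem only} controls those which lie in more than one. Therefore
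$$\int f\,dm(L)=\sum_{\ell(\alpha)\le D}\frac 1{L^{h-1}}\sum_{\phi\in\Stab(\alpha)}f\left(\tfrac 1L\phi\right)+O\left(\frac 1D\right)+o(1)$$
as $L\to\infty$, where the constant in $O(\cdot)$ depends only on $f$. By Proposition \ref{prop stabilizer}, the double sum tends to $\sum_{\ell(\alpha)\le D}\int f\,d\FM_\alpha$. The theorem follows on letting $D\to\infty$.
\end{proof}

Call a continuous homogeneous function $\Phi:\CE\to\BR_{\ge 0}$ a {\em size} if it is comparable to $\Vert\cdot\Vert$ on $\Map(\Sigma)$, and hence on $\CE$. The set $\{\Phi\le 1\}$ is then bounded. By homogeneity its boundary is $\FM$-null, and it has positive measure for each $\FM_\alpha$. Theorem \ref{main} and the Portmanteau theorem give
\begin{equation}\label{eq general count}
\lim_{L\to\infty}\frac{\vert\{\phi\in\CN\text{ with }\Phi(\phi)\le L\}\vert}{L^{h-1}}=\sum_\alpha\FM_\alpha(\{\Phi\le 1\})\in(0,\infty).
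\end{equation}

\begin{proof}[Proof of Theorems \ref{main counting} and \ref{main typical}]
The function $\Phi=\Vert\cdot\Vert_{F,G}$ is a size, so the first assertion of Theorem \ref{main counting} is a case of \eqref{eq general count}.

An element whose only periodic curve is $\alpha$ must fix $\alpha$. By Proposition \ref{prop stabilizer} and Lemma \ref{lem only}, the number of such elements in ${\bf N}_{F,G}(L)$ is asymptotic to $\FM_\alpha(\{\Phi\le 1\})\cdot L^{h-1}$. Thus
$$p_\alpha=\frac{\FM_\alpha(\{\Phi\le 1\})}{\FM(\{\Phi\le 1\})}.$$
These numbers are positive and add up to $1$. The bound on their tail follows from \eqref{eq tail}, because $F$ is comparable to $\ell$ and $\Phi$ to $\Vert\cdot\Vert$. This proves Theorem \ref{main typical}.

Finally, an element with exactly one periodic curve is reducible and has infinite order. Since $\sum_\alpha p_\alpha=1$, the proportion of such elements in ${\bf N}_{F,G}(L)$ tends to $1$. This proves the second assertion of Theorem \ref{main counting}.
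\end{proof}

\begin{rem}
Proposition \ref{prop tight} is quantitative, but Proposition \ref{prop independence} is not, and we obtain no rate of convergence in Theorem \ref{main counting}. For elements of finite order we only show that they are negligible. For them the bounds in \cite{DM} are much stronger than ours.
\end{rem}

\section{Examples}\label{sec examples}
We end by evaluating the limit for one family of sizes, and by showing that the assumption $h\ge 4$ is needed.

\begin{exa}\label{ex constant}
Let $\xi$ and $\xi'$ be filling systems. Then $\Phi(A)=\iota(\xi,A\xi')$ is a size. Rafi and Souto \cite{RS} counted all mapping classes of a closed surface with respect to such sizes, and their constant is the product of a factor depending on $\xi$ and one depending on $\xi'$. For $\CN$ we get a series of such products. Set
$$E_\alpha(\xi)=\frac 1{\iota(\xi,\alpha)}\prod_j\FM_{\Thu}(\{\lambda\in\ML(Y_j)\text{ with }\iota(\xi,\lambda)\le 1\}),$$
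and note that $E_\alpha$ is invariant under $\Stab(\alpha)$. We have $\Phi(\BD(\omega)\circ\rho)=x_0+\dots+x_k$, where
$$x_0=\vert s\vert\,\iota(\xi,\alpha)\,\iota(\alpha,\xi'),\qquad x_j=t_j\,\iota(\xi,\lambda_j)\,\iota(\mu_j,\rho\xi').$$
In polar coordinates, the $j$-th Thurston volume in $E_\alpha(\xi)$ is a constant multiple of $\int\iota(\xi,\lambda)^{-d_j}d\FP_j(\lambda)$. Substituting $x_0,\dots,x_k$ for $\vert s\vert,t_1,\dots,t_k$ and integrating out the laminations, we see that $\FW$ pushes forward to a constant multiple of
\begin{equation}\label{eq dirichlet law}
E_\alpha(\xi)\,E_\alpha(\xi')\cdot dx_0\prod_{j\ge 1}x_j^{d_j-1}dx_j.
\end{equation}
The measures $\FM_\alpha$ are permuted by conjugation. Hence \eqref{eq general count} becomes
$$\lim_{L\to\infty}\frac{\vert\{\phi\in\CN\text{ with }\iota(\xi,\phi\xi')\le L\}\vert}{L^{h-1}}=\sum_\alpha\mathfrak c_\alpha\,E_\alpha(\xi)\,E_\alpha(\xi'),$$
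where $\mathfrak c_\alpha>0$ depends only on the topological type of $\alpha$.

Formula \eqref{eq dirichlet law} also tells how the size is shared among the pieces of a reducible element, in analogy with the results of \cite{ES} for multicurves. On $\{\Phi\le 1\}$, the vector $(x_0,\dots,x_k)/\sum x_i$ has the Dirichlet distribution with parameters $(1,d_1,\dots,d_k)$. In particular the share of the twist has density $(h-2)(1-x)^{h-3}$ on $[0,1]$, whatever $\alpha$, $\xi$ and $\xi'$ are.
\end{exa}

\begin{exa}\label{ex torus}
Let $\Sigma$ be the once-punctured torus, so that $h=2$ and $\Map(\Sigma)=\mathrm{SL}_2(\BZ)$. If $X$ is the square torus, then $e^{d_\CT(X,\phi X)}$ is the operator norm of $\phi$. The reducible elements of infinite order are the matrices $\pm T_v^k$ with $v\in\BZ^2$ primitive and $k\neq 0$, and such a matrix has norm comparable to $\vert k\vert\cdot\vert v\vert^2$. The number of those of norm at most $L$ is therefore comparable to
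$$\sum_{v\text{ primitive},\ \vert v\vert^2\le L}\frac L{\vert v\vert^2}\asymp L\log L.$$
Each stabilizer still grows like $L^{h-1}$, but the series of their contributions diverges, and Theorem \ref{main counting} fails.
\end{exa}

\end{document}
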